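\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Regularity of maps without pseudoconvexity]{Regularity of CR-homeomorphisms and proper holomorphic maps without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every CR-homeomorphism between smooth CR-submanifolds of hypersurface type and of finite type is a $C^{\infty}$-diffeomorphism. We also prove that every proper holomorphic map from a smooth bounded domain of finite type in $\C^{n}$ onto a smooth bounded domain in $\C^{n}$ is smooth up to the boundary. Neither pseudoconvexity nor real analyticity is assumed.
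\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A CR-submanifold $M$ of complex Euclidean space carries the tangential operator $\overline{\partial}_{M}$, and the maps it annihilates are the CR-maps (\cite{BER}). A basic question is whether a continuous equivalence between two such structures must be smooth. Its global counterpart asks whether proper holomorphic maps between smooth bounded domains are smooth up to the boundary. This paper answers both questions under the sole assumption of finite type.

These questions are among the main reasons for studying compactness estimates. Fefferman settled the case of biholomorphisms between strictly pseudoconvex domains (\cite{Fefferman}). For pseudoconvex domains in general, compactness of the $\overline{\partial}$-Neumann operator gives global regularity of the Bergman projection, and this in turn gives smoothness of proper maps (\cite{BellLigocka, Bell, BellCatlin82, DF82}). Compactness holds on pseudoconvex domains of finite type (\cite{Catlin}). Munasinghe and Straube derived it, for the complex Green operator, from conditions on short time flows in complex tangential directions (\cite{MS}), and it can hold even in the presence of analytic discs (\cite{WYZ}). The local theorem for CR-homeomorphisms between pseudoconvex hypersurfaces of finite type is due to Bell and Catlin (\cite{BellCatlin88}).

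Without pseudoconvexity these estimates are not available, and the Bergman projection can be very irregular (\cite{Barrett}). Progress has come from reflection in Segre varieties, which requires real analytic hypersurfaces. Continuous CR-maps between real analytic hypersurfaces of finite type are analytic (\cite{Huang} in $\C^{2}$, \cite{DP03} in $\C^{n}$), and proper maps between bounded real analytic domains in $\C^{2}$ extend holomorphically (\cite{DP95}). For smooth hypersurfaces with target of finite type, smoothness on a dense open set is known for maps that already have some derivatives (\cite{LamelMir}). To our knowledge, the two theorems below are new even in $\C^{2}$, and the second is new even for biholomorphisms.

Throughout, smooth means $C^{\infty}$, and $n\geq 2$. A hypersurface $\{\varrho=0\}\subset\C^{n}$ is of finite type at $P$ if $\operatorname{ord}(\varrho\circ h)/\operatorname{ord}(h-P)$ is bounded as $h$ ranges over the nonconstant germs of holomorphic curves through $P$. This depends only on the Taylor series of $\varrho$ at $P$. By a theorem of D'Angelo, the points of finite type of any smooth hypersurface form an open set (\cite{DAngelo}). We take $\varrho$ to be the signed distance near the hypersurface, positive on the side under consideration. The \emph{normal disc} of radius $r$ at a boundary point $P$ with inner unit normal $\nu$ is the map $\zeta\mapsto P+r(1-\zeta)\nu$, $|\zeta|<1$.

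Our substitute for pseudoconvexity is the envelope of holomorphy $\widehat{D}$ of a bounded domain $D$. For $z\in D$, let $d(z)$ be the radius of the largest ball centered at $z$ that lifts to $\widehat{D}$ through $z$. For a unit vector $\nu$, let $d_{\nu}(z)$ be the radius of the largest disc $\{z+\zeta\nu\}$ that so lifts. Then $d_{\nu}\geq d\geq\operatorname{dist}(\cdot,bD)$, and $d$ is $1$-Lipschitz along paths in $D$. The functions $-\log d$ and $-\log d_{\nu}$ are plurisubharmonic, and bounded holomorphic functions extend to $\widehat{D}$ with the same bound (\cite{JP}, Chapters 1 and 2).

We also use the Landau--Kolmogorov inequality in the following form. Let $u$ be smooth on a ball, or on a truncated cone of fixed aperture, of size $r$. Then for all $k$ and all $\eps>0$,
\begin{equation}\label{interp}
|u|\leq\beta\leq 1\ \text{ and }\ r^{l}|\nabla^{l}u|\leq C_{l}\ \text{ for all } l
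\quad\Longrightarrow\quad r^{k}|\nabla^{k}u|\leq C_{k,\eps}\beta^{1-\eps}\;.
\end{equation}

Section \ref{local} contains the local result and section \ref{global} the global one. Their proofs occupy sections \ref{proof1} and \ref{proof2}.

\section{Results for CR-submanifolds}\label{local}

Let $M$ be a smooth CR-submanifold of hypersurface type, that is, of real dimension $(2n-1)$ and CR-dimension $(n-1)$. Near each point, a linear projection maps $M$ by a smooth CR-diffeomorphism onto a hypersurface in $\C^{n}$ (\cite{BER}). We say that $M$ is of finite type if these hypersurfaces are. A \emph{CR-homeomorphism} is a homeomorphism $f$ such that $f$ and $f^{-1}$ are CR in the sense of distributions.

\begin{theorem}\label{main}
Let $M_{1}$ and $M_{2}$ be smooth CR-submanifolds of hypersurface type and of finite type. Then every CR-homeomorphism $f:M_{1}\rightarrow M_{2}$ is a smooth diffeomorphism.
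\end{theorem}

\emph{Remark 1}: The theorem is local; the manifolds need not be compact or orientable. Some nondegeneracy is necessary. The hypersurface $\{\im w=|z_{1}|^{2}\}\subset\C^{3}$ has the CR-homeomorphism $(z_{1},z_{2},w)\mapsto(z_{1},z_{2}+\sqrt{w},w)$, which is not smooth.

\emph{Example 1}: In CR-dimension one, finite type means that the complex tangential vector fields and their iterated commutators span the tangent space. Consider
\[
\im w=|z|^{4}+\tfrac{7}{5}\re(z^{3}\overline{z})+\tfrac{1}{2}\re z^{4}+\psi(z)\;,
\]
where $\psi=O(|z|^{5})$ is real and smooth. The Levi form takes both signs in every neighborhood of the origin. Yet $\im w\geq0$ near the origin, so $\sqrt{w}$ is a continuous CR-function that is not smooth. Thus $\overline{\partial}_{M}$ is not hypoelliptic, while Theorem \ref{main} applies.

Finite type enters both of our proofs only through the next lemma.

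\begin{lemma}\label{short}
Let $V\subset\C^{n}$ be bounded and open, and let $\varrho$ be a smooth defining function, near $\overline{V}$, of a hypersurface of finite type. There are $\gamma,C>0$ such that every holomorphic map $h$ from the unit disc into $V$ with $|\varrho\circ h|\leq\delta$ satisfies $|h'(0)|\leq C\delta^{\gamma}$.
\end{lemma}

\begin{proof}
Otherwise there are $h_{j}$ and $\delta_{j}$ with $a_{j}:=|h_{j}'(0)|>j\delta_{j}^{1/j}$. The $a_{j}$ are bounded. Put $r_{j}=a_{j}^{2}/j$, so that $\delta_{j}\leq r_{j}^{j/2}$. Along a subsequence, $h_{j}(0)$ tends to a point $P$ of the hypersurface, and, say, the first component of $h_{j}'(0)$ is the largest. The image of $h_{j}$ then contains the graph $\Gamma_{j}$ of a uniformly bounded holomorphic map $\psi_{j}(z_{1})$, defined on a disc of radius $ca_{j}^{2}$ about the first coordinate of $h_{j}(0)$. Above the concentric circle of radius $r_{j}$, choose $P_{j}\in\Gamma_{j}$ with $|P_{j}-P|\geq r_{j}$. Then $P_{j}\rightarrow P$, and along a further subsequence the balls $B(P_{j},r_{j}/2)$ are disjoint.

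Set $e_{j}(z)=\varrho(z_{1},\psi_{j}(z_{1}))$. By Cauchy's estimates and \eqref{interp}, $|\nabla^{k}e_{j}|\leq C_{k}r_{j}^{j/4-k}$ on $B(P_{j},r_{j})$. Let $\chi$ be a cutoff function supported in $B(0,1/2)$ and equal to one near $0$. Then
\[
\tilde{\varrho}=\varrho-\sum_{j}\chi\big((z-P_{j})/r_{j}\big)e_{j}
\]
is smooth and has the same Taylor series at $P$ as $\varrho$. So $\{\tilde{\varrho}=0\}$ is of finite type at $P$. But it contains the germ of $\Gamma_{j}$ at $P_{j}$. This contradicts D'Angelo's theorem.
\end{proof}

The proof of Theorem \ref{main} runs as follows. The map $f$ extends to a biholomorphism $F$ between one-sided neighborhoods. Plurisubharmonicity of $-\log d$ shows that $F$ preserves the boundary distance $\delta$ up to factors $\delta^{\pm\eps}$, and plurisubharmonicity of $-\log d_{\nu}$ shows that it nearly preserves the real conormal direction. As a result, the normal components of the columns of $(F')^{-1}$ solve a Riemann--Hilbert problem on each transverse complex line, much as in Lempert's theory of stationary discs (\cite{Lempert}). They are therefore one derivative better than the columns themselves. High derivatives of these columns are thus holomorphic vector fields that are almost complex tangential. Their short time flows produce analytic discs close to $M_{1}$, and Lemma \ref{short} turns this into a fixed gain in regularity.

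\section{Results for bounded domains}\label{global}

For bounded domains we need no continuity assumption on the map, we can allow branching, and the target may be of infinite type.

\begin{theorem}\label{main2}
Let $\Omega_{1}$ and $\Omega_{2}$ be smooth bounded domains in $\C^{n}$, and assume that $b\Omega_{1}$ is of finite type. Then every proper holomorphic map $F:\Omega_{1}\rightarrow\Omega_{2}$ extends smoothly to $\overline{\Omega_{1}}$.
\end{theorem}

Applying the theorem to a biholomorphism and to its inverse gives Fefferman's theorem without pseudoconvexity.

\begin{corollary}
A biholomorphism between smooth bounded domains of finite type in $\C^{n}$ extends to a diffeomorphism of the closures.
\end{corollary}

\emph{Remark 2}: We make no claim when $b\Omega_{1}$ has points of infinite type, nor, in the local setting, for CR-maps that are not injective.

The starting point is the following comparison of the boundary distances $\delta_{1}$ and $\delta_{2}$. For pseudoconvex domains it is classical (\cite{Range, DF79}). The patching of translates in the proof comes from \cite{KerzmanRosay, Demailly}, and the iteration over scales is in the spirit of \cite{Chen}. We apply these devices to $d$ in place of the boundary distance.

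\begin{proposition}\label{distance}
Let $F:\Omega_{1}\rightarrow\Omega_{2}$ be a proper holomorphic map between smooth bounded domains in $\C^{n}$. There are $\eta,C>0$ with $\delta_{2}\circ F\leq C\delta_{1}^{\eta}$ and $\delta_{1}\leq C(\delta_{2}\circ F)^{\eta}$.
\end{proposition}

Let $m$ be the multiplicity of $F$. The power sums $\sum_{F(z)=w}z_{i}^{l}$, $1\leq l\leq m$, counted with multiplicity, are bounded holomorphic functions on $\Omega_{2}$. Paths in $\Omega_{2}$ lift to $\Omega_{1}$ from any initial preimage. The roots of a monic polynomial of degree $m$ depend $(1/m)$-H\"{o}lder continuously on its coefficients. Hence:
\begin{equation}\label{roots}
\begin{split}
&\text{if the power sums vary by at most $\beta$ along a path,}\\
&\text{then each lift of the path has diameter at most $C\beta^{1/m}$.}
\end{split}
\end{equation}

\begin{proof}[Proof of Proposition \ref{distance}]
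Let $\Omega$ be either domain. We first construct, for $0<t\leq t_{0}$, continuous plurisubharmonic functions $\varphi_{t}$ on $\Omega$ with
\begin{equation}\label{phi}
|\varphi_{t}+\log(d+t)|\leq C_{0}\;,
\end{equation}
where $C_{0}$ does not depend on $t$. Cover $\overline{\Omega}$ by finitely many balls $B_{i}$, with unit vectors $\nu_{i}$, such that for $z\in\Omega\cap2B_{i}$ and $0<t\leq t_{0}$ the point $z+t\nu_{i}$ lies in $\Omega$, at distance at least $t/2$ from $b\Omega$. Then
\[
\tfrac{1}{5}(d(z)+t)\leq\max\{t/2,\,d(z)-t\}\leq d(z+t\nu_{i})\leq d(z)+t\;.
\]
Choose $\chi_{i}\in C^{\infty}_{0}(2B_{i})$ with $\chi_{i}=2$ on $B_{i}$, and $K$ such that all $\chi_{i}+K|z|^{2}$ are plurisubharmonic. Set
\[
\varphi_{t}(z)=\max_{i:\,z\in2B_{i}}\big(\chi_{i}(z)-\log d(z+t\nu_{i})\big)+K|z|^{2}\;.
\]
Because $2>\log5$, the $i$-th function does not realize the maximum near the boundary of $2B_{i}$. So $\varphi_{t}$ is plurisubharmonic, and \eqref{phi} holds.

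Next, let $g$ be a positive continuous function on the unit disc, and suppose that for $0<t\leq t_{0}$ the function $-\log(g+t)$ is within $C_{0}$ of a subharmonic function. Put $\mu(y)=\min\{t_{0},\inf_{|\zeta|\leq e^{-y}}g\}$. The maximum principle on the annulus $e^{-y}<|\zeta|<1$ gives
\[
g+t\geq e^{-2C_{0}}\sqrt{t\mu(y)}\quad\text{for }|\zeta|\leq e^{-y/2}\;.
\]
For $t=e^{-4C_{0}}\mu(y)/4$ the right hand side equals $2t$. Thus $\mu(y/2)\geq e^{-4C_{0}}\mu(y)/4$, and by iteration $g(\zeta)\geq c\mu(1)(1-|\zeta|)^{N}$, with $c$ and $N$ depending only on $C_{0}$.

Write $d_{j}$ for the function $d$ of $\Omega_{j}$. We apply this to $d_{2}\circ F$ on the normal discs of $\Omega_{1}$, and to $w\mapsto\min_{F(z)=w}d_{1}(z)$ on those of $\Omega_{2}$, all of a fixed small radius. In the second case we use that the maximum of $\varphi_{t}$ over the fibers is plurisubharmonic on $\Omega_{2}$. The result is
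\[
d_{2}\circ F\geq c\,\delta_{1}^{N}\;,\qquad d_{1}\geq c\,(\delta_{2}\circ F)^{N}\;.
\]

Let $z$ be near $b\Omega_{1}$. If $d_{1}(z)\leq\delta_{1}(z)^{1/2}$, the first inequality of the proposition follows at $z$. Otherwise Cauchy's estimate in $\widehat{\Omega_{1}}$ gives $|F'|\leq C\delta_{1}(z)^{-1/2}$ on the shortest segment from $z$ to $b\Omega_{1}$. As $F$ is proper, $\delta_{2}(F(z))\leq C\delta_{1}(z)^{1/2}$.

Likewise, with $w=F(z)$, the second inequality follows if $d_{2}(w)\leq\delta_{2}(w)^{1/2}$. Otherwise the power sums vary by at most $C\delta_{2}(w)^{1/2}$ on the shortest segment from $w$ to $b\Omega_{2}$. A lift of this segment from $z$ tends to $b\Omega_{1}$, so \eqref{roots} gives $\delta_{1}(z)\leq C\delta_{2}(w)^{1/(2m)}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof1}

We may assume that $M_{1}$ and $M_{2}$ are hypersurfaces in $\C^{n}$ and that $f(0)=0$. By the approximation theorem of Baouendi and Tr\`{e}ves (\cite{BT}), $f^{-1}$ is a uniform limit of polynomial maps $Q_{l}$ near $0\in M_{2}$. So $Q_{l}\circ f\rightarrow\mathrm{id}$ uniformly on a neighborhood $K$ of $0$ in $M_{1}$. Since $M_{1}$ contains no complex hypersurface, Tr\'{e}preau's theorem (\cite{Trepreau}) provides a one-sided neighborhood $D$ of $0$ to which all continuous CR-functions on $K$ extend holomorphically, continuously up to $M_{1}$ and with the same bound.

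Let $F$ be the extension of $f$. Then $Q_{l}\circ F\rightarrow\mathrm{id}$ on $K\cup D$, so $F$ is injective there. As $f(K)$ is a neighborhood of $0$ in $M_{2}$, the points of $D$ near $0$ are mapped into one side of $M_{2}$. Call the two sides $\Omega_{j}=\{\varrho_{j}>0\}$. By invariance of domain, $F$ is a homeomorphism between neighborhoods of $0$ in $\overline{\Omega_{1}}$ and $\overline{\Omega_{2}}$, and it is biholomorphic off $M_{1}$. We set
\[
H=F^{-1}\;,\qquad U=\varrho_{1}\circ H\;,\qquad Y=(F')^{-1}=H'\circ F\;.
\]
The situation is symmetric in $F$ and $H$. All estimates below are proved near $0$. Every nearby point of $M_{1}$ can serve as the origin, so they hold locally uniformly on a fixed neighborhood. Envelopes refer to the intersection of $\Omega_{j}$ with a small fixed ball on which $F$, respectively $H$, is defined and bounded.

\begin{lemma}\label{exponent}
For every $\eps>0$, we have $U\leq C_{\eps}\varrho_{2}^{1-\eps}$ on $\Omega_{2}$ and $\varrho_{2}\circ F\leq C_{\eps}\varrho_{1}^{1-\eps}$ on $\Omega_{1}$.
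\end{lemma}

\begin{proof}
By symmetry it suffices to treat $U$; here $d$ refers to $\Omega_{2}$. Fix $0<\theta<1$, and let $\nu$ be the inner normal of $\Omega_{2}$ at $0$. There are a ball $B$ about $0$ and $t_{0}>0$ such that $d(w+t\nu)\geq(1-\theta/4)t$ for $w\in\Omega_{2}\cap B$ and $0<t\leq t_{0}$. By continuity, $F$ maps the normal discs of a small fixed radius at points near $0$ into $B$. Let $g$ be the composition of $F$ with such a disc, and put $\mu(y)=\min\{t_{0},\inf_{|\zeta|\leq e^{-y}}d\circ g\}$.

Take $t=\mu(y)/4$. The superharmonic function $\log d(g+t\nu)$ is at least $\log((1-\theta/4)t)$ everywhere, and at least $\log(3t)$ for $|\zeta|\leq e^{-y}$. For $|\zeta|\leq e^{-\theta y}$ we conclude that
\[
d\circ g+t\geq d(g+t\nu)\geq3^{\theta}(1-\theta/4)t\geq(1+\theta/2)t\;.
\]
Thus $\mu(\theta y)\geq\theta\mu(y)/8$. Choosing $\theta$ small and iterating gives $d\circ F\geq c_{\eps}\varrho_{1}^{1+\eps}$. Hence $U\leq C_{\eps}d^{1-\eps}$ near $0$.

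Now fix $w\in\Omega_{2}$ and let $r=\min\{d(w),r_{0}\}$, with $r_{0}$ small. We are done if $r\leq10\varrho_{2}(w)$. Otherwise, consider the connected set $B(w,r/2)\cap\Omega_{2}$. There $U\leq C_{\eps}r^{1-\eps}$. Also $r^{l}|\nabla^{l}U|\leq C_{l}$ there, because $H$ extends boundedly to $B(w,r)$. Apply \eqref{interp} on truncated cones with vertices on the shortest segment from $w$ to $M_{2}$. We obtain $|\nabla U|\leq C_{\eps}r^{-2\eps}$ on this segment. Since $U=0$ on $M_{2}$, it follows that $U(w)\leq C_{\eps}\varrho_{2}(w)^{1-2\eps}$.
\end{proof}

Lemma \ref{exponent} and \eqref{interp}, used on the balls $B(w,\varrho_{2}(w)/2)$, give
\begin{equation}\label{Uder}
|\nabla^{k}U|\leq C_{k,\eps}\,\varrho_{2}^{1-k-\eps}\;.
\end{equation}
The map $H$ sends such a ball to within $C\varrho_{2}(w)^{1/2}$ of $M_{1}$. So $|H'|\leq C\varrho_{2}^{\gamma/2-1}$ by Lemma \ref{short}, and similarly for $F$. By the Hardy--Littlewood lemma there is $\sigma\in(0,1/2)$ such that
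\begin{equation}\label{holder}
F,H\in C^{\sigma}\ \text{ up to the boundary, and }\ |Y|\leq C\varrho_{1}^{\sigma-1}\;.
\end{equation}

We shall work on \emph{slices}. Let $p\in\Omega_{1}$ be near $0$, and let $v$ be a unit vector near the inner normal at $0$. The line $p+\C v$ meets $M_{1}$ transversally. Parametrize a piece of $\Omega_{1}\cap(p+\C v)$ of fixed size by a conformal map $\phi$ from a half disc in $\{\zeta=x+iy:y>0\}$, so that the diameter goes into $M_{1}$ and $p=\phi(iy_{0})$. By the Kellogg--Warschawski theorem, we may take $\phi$ and $\phi^{-1}$ smooth up to the boundary, with bounds independent of $p$ and $v$. In particular, $\varrho_{1}\circ\phi$ is comparable to $y$. We shrink the half disc by fixed factors without comment.

Regard $\partial\varrho_{1}$ as a row vector. Let $\Theta$ be a smooth extension of $\partial\varrho_{1}\circ\phi|_{y=0}$ such that $\overline{\partial}\Theta$ vanishes to infinite order at $y=0$, and put
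\[
G=\Theta\,(Y\circ\phi)\;.
\]
By \eqref{holder} and Cauchy's estimates, $\overline{\partial}G$ and all its derivatives vanish to infinite order at $y=0$. So $G$ is the sum of a holomorphic function and a function that is smooth up to the diameter, with uniform bounds. Moreover, since $(\partial\varrho_{1})Y=(\partial U)\circ F$,
\begin{equation}\label{G}
G=(\partial U)\circ F\circ\phi+O(y^{\sigma})\;,\qquad|G|\leq C_{\eps}y^{-\eps}\;.
\end{equation}

The next lemma is the main step. Its conclusion is natural where $F$ extends across $M_{1}$. The proof shows that a failure of the conclusion would itself force such an extension.

\begin{lemma}\label{conormal}
There are $c>0$ and a real function $\lambda$ on $\Omega_{2}$ such that $\partial U=\lambda\,\partial\varrho_{2}+O(\varrho_{2}^{c})$.
\end{lemma}

\begin{proof}
Let $w\in\Omega_{2}$, $p=H(w)$, and $\delta=\varrho_{1}(p)$. Let $e$ be a real unit vector with $e\cdot\nabla\varrho_{2}(w)=0$, and put $a=\sigma/100$. Since $e$ may be replaced by $-e$, it is enough, by Lemma \ref{exponent}, to rule out
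\begin{equation}\label{bad}
e\cdot\nabla U(w)<-\delta^{a/2}
\end{equation}
for small $\delta$. Assume \eqref{bad}. We use the scales $h\ll\tau\ll\delta\ll R\ll T$ given by
\[
h=\delta^{1+2a},\quad\tau=\delta^{1+a},\quad R=\delta^{1-a},\quad T=\delta^{1-8a}\;.
\]
Note that $T\delta^{\sigma}$ and $R^{2}/T$ are $o(h)$.

Set $w'=w+\tau e$, $p'=H(w')$, and $\delta'=\varrho_{1}(p')$. By \eqref{Uder} and Lemma \ref{exponent}, $|\nabla^{2}U|\leq C\delta^{-1-a/4}$ on $[w,w']$. Hence $\delta'$ is comparable to $\delta$, and
\begin{equation}\label{drop}
e\cdot\nabla U(w')\leq-\tfrac{1}{2}\delta^{a/2}\;,\qquad\delta'\leq\delta-\tfrac{1}{2}\tau\delta^{a/2}\;.
\end{equation}

Let $p_{0}$ be the point of $M_{1}$ nearest to $p$, with inner normal $\nu$. Put $g_{0}(\zeta)=p_{0}-i\zeta\nu$ on $Q=\{|\zeta|\leq R,\ y\geq h\}$. Then $g_{0}(i\delta)=p$ and $\varrho_{1}\circ g_{0}=y+O(R^{2})$. Lemma \ref{exponent} gives $\varrho_{2}\circ F\circ g_{0}\geq\delta^{1+3a}$. By \eqref{holder}, $|F\circ g_{0}-w|\leq CR^{\sigma}$. So $\varrho_{2}$ changes by only $O(\tau R^{\sigma})=o(\delta^{1+3a})$ along the segments from $F\circ g_{0}$ to $F\circ g_{0}+\tau e$. Therefore
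\[
g=H(F\circ g_{0}+\tau e)
\]
is a holomorphic map from a neighborhood of $Q$ into $\Omega_{1}$, with $g(i\delta)=p'$. By \eqref{Uder} and \eqref{holder},
\[
\varrho_{1}\circ g>0\;,\qquad|\varrho_{1}\circ g-y|\leq C\tau\delta^{-a/4}\;,\qquad|g-p_{0}|\leq C\delta^{\sigma}\;.
\]

With $d_{\nu}$ referring to $\Omega_{1}$, the function $S=T\log\big(d_{\nu}(g+T\nu)/T\big)$ is superharmonic. We have $d_{\nu}(g+T\nu)\geq\varrho_{1}(g+T\nu)\geq T+\varrho_{1}\circ g-h$. As $R^{2}/T=o(h)$, this gives $S\geq\varrho_{1}\circ g-2h$. So $S-y\geq-3h$ on the straight part of $bQ$, and $S-y\geq-C\tau\delta^{-a/4}$ on the circular part. The circular part has harmonic measure $O(\delta/R)=O(\delta^{a})$ at $i\delta$. It follows that $S(i\delta)\geq\delta-C\tau\delta^{3a/4}$. Together with \eqref{drop}, this yields
\begin{equation}\label{protrude}
d_{\nu}(p'+T\nu)\geq T+S(i\delta)\geq T+\delta'+h\;.
\end{equation}

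Let $q\in M_{1}\cap(p'+\C\nu)$ with $|q-p'|\leq R$. The real component of $q-p'$ along $\nu$ is $-\delta'+O(R\delta^{\sigma})$. So the distance from $q$ to $p'+T\nu$ is $T+\delta'+o(h)$, and $q$ lies in the disc that lifts to the envelope by \eqref{protrude}. The segment from $q$ to $p'+T\nu$ lies in $\Omega_{1}$, except for $q$. Consequently $F$ and $1/\det F'$ extend holomorphically across $q$. Then $U$ is smooth near $F(q)$, and $\nabla U$ is a positive multiple of $\nabla\varrho_{2}$ at $F(q)$. Put $e'=e+\delta^{a}\nabla\varrho_{2}(w)$. Since $|F(q)-w|\leq CR^{\sigma}=o(\delta^{a})$, we obtain $e'\cdot\nabla U(F(q))\geq0$.

Now take the slice through $p'=\phi(iy_{0})$ in the direction $\nu$, and consider $2\re(Ge')$ on the half disc of radius $c_{0}R$, for a small constant $c_{0}$. It is continuous up to the diameter, and nonnegative there. Its Laplacian is bounded, and it is at least $-Cy^{-a/4}$ by \eqref{G}. The Poisson formula for the half disc gives
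\[
2\re(G(iy_{0})e')\geq-C(\delta/R)R^{-a/4}-CR^{2}\geq-C\delta^{3a/4}\;.
\]
By \eqref{G}, the left hand side is $e\cdot\nabla U(w')+O(\delta^{3a/4})$. This contradicts \eqref{drop}.
\end{proof}

\begin{lemma}\label{RH}
Suppose $F\in C^{s}$ up to the boundary, where $s>0$ is not an integer. Then $|\partial_{\zeta}^{k}G|\leq C_{k}y^{s-k}$ for $k>s$, uniformly over all slices.
\end{lemma}

\begin{proof}
The row vector $b=\partial\varrho_{2}\circ F\circ\phi$ is of class $C^{s}$. After a unitary change of the target coordinates, its last component $b_{n}$ is close to $1/2$. By Lemma \ref{conormal} and \eqref{G}, $G=\lambda b+O(y^{c})$ for some $c>0$, where $\lambda$ is real and $O(y^{-\eps})$ for every $\eps>0$.

By Privalov's theorem there is a holomorphic $g$ of class $C^{s}$ with $\im g=\arg b_{n}$ on the diameter. Then $\im(e^{-g}b_{n})=O(y^{\min\{s,1\}})$, so $\im(e^{-g}G_{n})\rightarrow0$ uniformly as $y\rightarrow0$. Also $\overline{\partial}(e^{-g}G_{n})$ and its derivatives vanish to infinite order at $y=0$. Thus $e^{-g}G_{n}$ differs by a smooth function from a holomorphic function whose imaginary part is continuous up to the diameter and smooth on it. Hence $e^{-g}G_{n}$ is smooth, and $G_{n}\in C^{s}$, with uniform bounds.

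Finally, $G=G_{n}b/b_{n}+O(y^{c})$. So $G$ is continuous up to the diameter and of class $C^{s}$ on it. Since $G$ is holomorphic modulo a smooth function, the estimate follows from Cauchy's formula.
\end{proof}

We can now finish the proof. Suppose $F,H\in C^{s}$ for all $s<s_{0}$. By \eqref{holder}, this holds with $s_{0}=\sigma$. We show that it then holds with $s_{0}+\gamma$ in place of $s_{0}$, where $\gamma$ is an exponent from Lemma \ref{short} valid for both hypersurfaces.

Let $s<s_{0}$ be a noninteger close to $s_{0}$. We have
\begin{equation}\label{apriori}
|\nabla^{l}Y|\leq C_{l}(1+\varrho_{1}^{s-1-l})\;,\quad l\geq0\;.
\end{equation}
If $s_{0}\leq1$, this follows from $Y=H'\circ F$, Lemma \ref{exponent}, and Cauchy's estimates. If $s_{0}>1$, it holds because $Y=(F')^{-1}\in C^{s-1}$.

Fix $k>s_{0}+\gamma+1$, and expand $\partial_{\zeta}^{k}G$ by the product and chain rules. The terms with fewer than $k$ derivatives on $Y$ are $O(\varrho_{1}^{s-k})$ by \eqref{apriori}. So is the error made by replacing $\Theta$ with $\partial\varrho_{1}$ in the remaining term. Lemma \ref{RH} therefore gives $|(\partial\varrho_{1})\partial_{v}^{k}Y|\leq C\varrho_{1}^{s-k}$. As $v$ ranges over an open subset of the unit sphere, the operators $\partial_{v}^{k}$ span all holomorphic derivatives of order $k$. So every column $W$ of $\partial^{\beta}Y$, $|\beta|=k$, is a holomorphic vector field with
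\[
|W|\leq C\varrho_{1}^{s-1-k}\;,\qquad|W\varrho_{1}|\leq C\varrho_{1}^{s-k}\;.
\]

Let $\varrho_{1}(p)=\delta$. On $\{\delta/2\leq\varrho_{1}\leq2\delta\}$, the field $Z=\delta^{k+1-s}W$ satisfies $|Z|\leq C$ and $|Z\varrho_{1}|\leq C\delta$. Hence the flow of $Z$ through $p$ exists for all complex times in a disc of fixed radius, and it stays in this layer and near $0$. It is an analytic disc to which Lemma \ref{short} applies. We get $|Z(p)|\leq C\delta^{\gamma}$, that is,
\[
|\nabla^{k}Y|\leq C\varrho_{1}^{s+\gamma-1-k}\;.
\]

We integrate this along normals. If $s_{0}+\gamma\leq1$, we find $|Y|\leq C\varrho_{1}^{s+\gamma-1}$, so that $H\in C^{s+\gamma-\eps}$ by Lemma \ref{exponent}. If $s_{0}+\gamma>1$, we may assume that $s+\gamma$ is a noninteger greater than one, and we find $Y\in C^{s+\gamma-1}$. The equation $H'=Y\circ H$ shows first that $H$ is Lipschitz, and then, inductively, that $H\in C^{s+\gamma}$. By symmetry the same holds for $F$. Since $\gamma$ is fixed, iteration shows that $F$ and $H$ are smooth up to the boundary. Theorem \ref{main} is proved.

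\section{Proof of Theorem \ref{main2}}\label{proof2}

Let $J=\det F'$; it is square integrable, by the change of variables formula. As in \cite{Bell, BellCatlin82, DF82}, we first show that the functions $JF^{\alpha}$ are smooth, and then divide by $J$. Those papers use the Bergman projection for the first step. We use a localization in the target instead, which the following lemma makes possible.

\begin{lemma}\label{finite}
For $w_{0}\in b\Omega_{2}$, there are only finitely many points of $b\Omega_{1}$ that are limits of sequences $z_{j}\in\Omega_{1}$ with $F(z_{j})\rightarrow w_{0}$.
\end{lemma}

\begin{proof}
It suffices to show that the power sums are H\"{o}lder continuous on $\overline{\Omega_{2}}$. Let $\delta=\delta_{2}(w)$ be small. The function $\Pi(w)=\prod_{F(z)=w}J(z)$ is holomorphic on $\Omega_{2}$. By Cauchy's estimate and Proposition \ref{distance}, $|\Pi|\leq\delta^{-C}$ on $B(w,\delta/2)$. The integral of $\sum_{F(z)=w}|J(z)|^{-2}$ over $\Omega_{2}$ is the volume of $\Omega_{1}$. So $|\Pi(w_{*})|\geq\delta^{C}$ at some point $w_{*}\in B(w,\delta/100)$.

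By Jensen's formula, on any complex line through $w_{*}$ there are $O(|\log\delta|)$ zeros of $\Pi$ within $\delta/4$ of $w_{*}$. The line thus contains a circle about $w_{*}$, of radius between $\delta/8$ and $\delta/6$, at distance at least $c\delta/|\log\delta|$ from the zeros. On discs of radius $c\delta/|\log\delta|$ centered on the circle, the branches of $F^{-1}$ are holomorphic, with values within $C\delta^{\eta}$ of $b\Omega_{1}$. By Lemma \ref{short}, their derivatives are $O(\delta^{\eta\gamma-1}|\log\delta|)$ on the circle. The same bound holds for the derivatives of the power sums along the line, on the circle and hence inside it. So the power sums vary by $O(\delta^{\eta\gamma/2})$ on $B(w_{*},\delta/8)$. Cauchy's estimate and the Hardy--Littlewood lemma finish the proof.
\end{proof}

From now on $\delta=\delta_{1}$, and $\|\cdot\|_{E}$ is the $\mathcal{L}^{2}$-norm over $E\cap\Omega_{1}$. The symbol $\partial^{\beta}$ always denotes holomorphic derivatives. We need two elementary inequalities. If $u$ is holomorphic on $\Omega_{1}$, $\chi\in C^{\infty}(\overline{\Omega_{2}})$, and $|\beta|\leq k$, then
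\begin{equation}\label{jet}
|\partial^{\beta}(u\,\chi\circ F)|\leq C_{k}\Big(\sum_{|\alpha|\leq k}|\partial^{\alpha}\chi|\circ F\Big)\sum_{|\alpha|\leq k}|\partial^{\beta}(uF^{\alpha})|\;.
\end{equation}
Indeed, the left hand side at $z$ does not change when $\chi$ is replaced by the polynomial $\sum_{|\alpha|\leq k}\partial^{\alpha}\chi(F(z))(w-F(z))^{\alpha}/\alpha!$.

The second inequality is Bell's integration by parts (\cite{Bell}), valid on either domain. Let $\psi$ be supported in a small ball about a boundary point, with $\varrho^{|\beta|}\partial^{\beta}\psi\in\mathcal{L}^{2}$ for $|\beta|\leq N$. Let $g$ be holomorphic and square integrable on the part of the domain in this ball. Then
\begin{equation}\label{bell}
\Big|\int\psi\overline{g}\,\Big|\leq C_{N}\int\varrho^{N}\sum_{|\beta|\leq N}|\partial^{\be ta}\psi|\,|g|\;.
\end{equation}
To see this, take a constant holomorphic derivative $L$ with $L\varrho\neq0$ on the ball, and use $N$ times the identity
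\[
\int\varrho^{j}\psi\overline{g}=-\frac{1}{j+1}\int\varrho^{j+1}L\Big(\frac{\psi}{L\varrho}\Big)\overline{g}\;.
\]

\begin{lemma}\label{products}
For every multi-index $\alpha$, $JF^{\alpha}\in C^{\infty}(\overline{\Omega_{1}})$.
\end{lemma}

\begin{proof}
Fix $k\geq3$. Let $A=\sum_{|\alpha|,|\beta|\leq k}|\partial^{\beta}(JF^{\alpha})|$, and let $A'$ be the part of the sum with $|\beta|<k$. Since $JF^{\alpha}\in\mathcal{L}^{2}$, we have $\delta^{k}A\in\mathcal{L}^{2}$. For $w\in b\Omega_{2}$, let $a(w)$ be the infimum of the numbers $a\geq0$ such that
\[
\|A\|_{F^{-1}(B)\cap\{\delta>t\}}=O(t^{-a})\quad\text{for some ball $B$ about $w$.}
\]
The function $a$ is upper semicontinuous, and $a\leq k$. We claim that $a\leq2$. As $k$ is arbitrary, all derivatives of $JF^{\alpha}$ are then $O(\delta^{-n-3})$, which proves the lemma.

Suppose $\max a>2$. Choose $\kappa>0$ with $\kappa|w|^{2}\leq1/100$ on $\overline{\Omega_{2}}$. Let $w_{0}$ maximize $a+\kappa|w|^{2}$ on $b\Omega_{2}$, and put $a_{0}=a(w_{0})\geq\max a-1/100$. Set
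\[
\ell(w)=2\kappa\langle w-w_{0},w_{0}\rangle\;,\qquad b(w)=\kappa(|w|^{2}-|w_{0}|^{2})=\re\ell(w)+\kappa|w-w_{0}|^{2}\;.
\]
Then $a\leq a_{0}-b$, $|b|\leq1/100$, and $|\ell|<1/20$. Cover $b\Omega_{2}$ by finitely many small balls from the definition of $a$. For $\eps>0$, $\tau>0$, and $0<t\leq1/2$, we obtain
\begin{align}
\|t^{-b\circ F}A\|_{\{\delta>\tau\}}&\leq C_{\eps}t^{-\eps}\tau^{-a_{0}}\max\{\tau/t,\,t/\tau\}^{1/4}\;,\label{E1}\\
\|\delta^{k}t^{-b\circ F}A\|_{\{\delta\leq t\}}&\leq C_{\eps}t^{k-a_{0}-\eps}\;,\label{E2}\\
\|A'\|_{\{\delta>\tau\}}&\leq C\tau^{1-a_{0}-1/50}\;.\label{E3}
\end{align}
For \eqref{E2}, sum over dyadic layers on the balls where $a(w)<k$, and use $\delta^{k}A\in\mathcal{L}^{2}$ on the others. For \eqref{E3}, integrate the bound $\|A\|_{\{\delta>\tau\}}\leq C\tau^{-a_{0}-1/50}$ along normals.

Fix $|\alpha|\leq k$, and put $u=JF^{\alpha}t^{-\ell\circ F}$. Then $\|u\|_{\Omega_{1}}\leq Ct^{-1/20}$. By \eqref{jet},
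\begin{equation}\label{uder}
|\partial^{\beta}u|\leq C|\log t|^{k}\,t^{\kappa|F-w_{0}|^{2}}\,t^{-b\circ F}A\;,\quad|\beta|\leq k\;,
\end{equation}
and $|\partial^{\beta}u|\leq Ct^{-1/20}A'$ when $|\beta|<k$.

About the finitely many points given by Lemma \ref{finite}, choose disjoint small balls $V_{i}$. Choose a small $r>0$ with $F^{-1}(B(w_{0},2r))\subset\bigcup_{i}\frac{1}{4}V_{i}$. Let $V$ be one of the balls. Let $\nu$ be a unit vector near the inner normal at its center, and put $L=\sum\nu_{j}\partial/\partial z_{j}$ and $D=-L$. We may assume that $|L\delta|\geq1/4$ and $|\arg L\delta|\leq1/(100k)$ near the boundary in $2V$. Take $\theta\in C^{\infty}_{0}(V)$ with $\theta\geq0$ and $\theta=1$ on $\frac{1}{2}V$. Take $\chi\in C^{\infty}_{0}(B(w_{0},2r))$ with $\chi=1$ on $B(w_{0},r)$.

We regularize $u$ at the scale $t$. With $q=2k+2$ and a small fixed $\tau_{0}$, set
\[
v(z)=\int_{0}^{\tau_{0}}u(z+\tau\nu)\,\frac{\tau^{q-1}e^{-\tau/t}}{(q-1)!\,t^{q}}\,d\tau\;,\quad z\in V\cap\Omega_{1}\;.
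\]
Then $v$ is holomorphic, and $(1+tD)^{q}v=u+O(t^{\infty})$. From \eqref{E1}, \eqref{E3}, \eqref{uder}, Cauchy's estimates, and Minkowski's inequality, we get for $\tau\geq0$
\begin{equation}\label{vder}
\begin{split}
\|D^{j}v\|_{V\cap\{\delta>\tau\}}&\leq C_{\eps}t^{-\eps}(\tau+t)^{k-j-a_{0}}(1+\tau/t)^{1/4}\;,\quad k\leq j\leq2k+1\;,\\
\|D^{j}v\|_{V}&\leq Ct^{1/2-a_{0}}\;,\quad j<k\;.
\end{split}
\end{equation}
The integrals converge at $0$ because $q-1+k-j-a_{0}-1/4>-1$. Put $g=D^{2k}v$. We estimate
\[
I=\int\theta u\overline{g}=\int_{V}(\chi\circ F)u\overline{g}+\int\theta(1-\chi\circ F)u\overline{g}
\]
from above and from below. All these integrals are over subsets of $\Omega_{1}$.

The map $F$ is proper from $V\cap F^{-1}(B(w_{0},2r))$ to $B(w_{0},2r)\cap\Omega_{2}$. So $g_{*}(w)=\sum_{z\in V,\,F(z)=w}g(z)/J(z)$ is square integrable on the latter set and holomorphic off the critical values, hence holomorphic. The first integral equals $\int_{\Omega_{2}}\chi w^{\alpha}t^{-\ell}\,\overline{g_{*}}$. Use \eqref{bell} on $\Omega_{2}$, with $\eta N\geq2k$, and then Proposition \ref{distance}. This bounds the first integral by
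\[
Ct^{-1/20}\int_{V}\delta^{2k}|g||J|\leq Ct^{-1/20}\|u\|_{\Omega_{1}}\leq Ct^{-1/10}\;.
\]

In the second integral, the integrand is supported where $|F-w_{0}|\geq r$. By \eqref{bell} with $N=k$, and by \eqref{jet} applied to $(1-\chi)w^{\alpha}t^{-\ell}$, this integral is at most
\[
C|\log t|^{k}\,t^{\kappa r^{2}}\int_{V}\delta^{k}t^{-b\circ F}A\,|g|\;.
\]
By \eqref{E2} and \eqref{vder}, the region $\delta\leq t$ contributes $O(t^{-2a_{0}-2\eps})$ to the last integral. By \eqref{E1} and \eqref{vder}, the layer $\tau<\delta\leq2\tau$, $\tau=2^{l}t$, contributes $O(t^{-2\eps}\tau^{-2a_{0}}(\tau/t)^{1/2})$. Summing over $l\geq0$ gives
\begin{equation}\label{upper}
|I|\leq Ct^{-2a_{0}+\kappa r^{2}/2}\;.
\end{equation}

For the lower bound, write
\[
I=\sum_{j=0}^{q}\binom{q}{j}t^{j}\int\theta\,D^{j}v\,\overline{D^{2k}v}+O(t^{\infty})\;.
\]
We may compute as if $v$ were smooth up to the boundary. Indeed, the translates $v(\cdot+\tau\nu)$ are smooth and satisfy \eqref{vder}, and we let $\tau\rightarrow0$ in the resulting inequality \eqref{lower}.

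Let $\omega=\overline{L\delta}/L\delta$. The field $\overline{L}-\omega L$ is tangent to $b\Omega_{1}$. So for holomorphic $f_{1},f_{2}$ and $\psi\in C^{\infty}_{0}(V)$,
\[
\int\psi f_{1}\overline{Df_{2}}=\int\psi\omega\,Df_{1}\,\overline{f_{2}}+\int\psi'f_{1}\overline{f_{2}}\;,
\]
with $\psi'\in C^{\infty}_{0}(V)$ depending only on $\psi$. We use this to distribute the derivatives evenly. With $p=k+\lfloor j/2\rfloor$ and $p'=k+\lceil j/2\rceil$, the $j$-th integral becomes
\begin{equation}\label{balanced}
\int\theta\omega^{p-j}D^{p}v\,\overline{D^{p'}v}\;.
\end{equation}
The errors are bounded by sums of products $C\|D^{i}v\|_{V}\|D^{i'}v\|_{V}$ with $|i-i'|\leq1$ and $i+i'<2k+j$. By \eqref{vder}, $t^{j}$ times such a product is $O(t^{-2a_{0}+1/4})$.

For even $j$, the real part of \eqref{balanced} is at least $\frac{1}{2}\int\theta|D^{p}v|^{2}$, since $\re\omega^{p-j}\geq1/2$. For odd $j$, the divergence theorem shows that \eqref{balanced} equals
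\[
-\int\theta\omega^{p-j}\overline{L}|D^{p}v|^{2}=\int_{b\Omega_{1}}\theta\omega^{p-j}\,\overline{L\delta}\,|D^{p}v|^{2}+O(\|D^{p}v\|_{V}^{2})\;.
\]
The boundary integral has nonnegative real part, and the last term is an error of the kind just estimated. Keeping only the main term with $j=0$, we obtain
\begin{equation}\label{lower}
\re I\geq\tfrac{1}{2}\int\theta|D^{k}v|^{2}-Ct^{-2a_{0}+1/4}\;.
\end{equation}

Let $c=\kappa r^{2}/4$, which we may assume is less than $1/8$. By \eqref{upper} and \eqref{lower}, $\|D^{k}v\|_{\frac{1}{2}V}\leq Ct^{c-a_{0}}$. Cauchy's estimates give the same bound for $D^{k}u=(1+tD)^{q}D^{k}v+O(t^{\infty})$ on $\frac{1}{4}V\cap\{\delta>t\}$. We let $V$ range over the $V_{i}$, and $\nu$ over finitely many directions whose $k$-th powers span the derivatives of order $k$. Then
\[
\|\partial^{\beta}(JF^{\alpha}t^{-\ell\circ F})\|_{F^{-1}(B(w_{0},r))\cap\{\delta>t\}}\leq Ct^{c-a_{0}}\;,\quad|\alpha|\leq k,\ |\beta|=k\;.
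\]

Finally, we remove the weight by applying \eqref{jet} to the holomorphic function $Jt^{-\ell\circ F}$ and the multiplier $w^{\alpha}t^{\ell}$. Let $B'\subset B(w_{0},r)$ be a ball about $w_{0}$ on which $|\ell|\leq c/4$. Using also \eqref{E3}, we find $\|A\|_{F^{-1}(B')\cap\{\delta>t\}}\leq Ct^{c/2-a_{0}}$. This contradicts $a(w_{0})=a_{0}$.
\end{proof}

It remains to divide by $J$. This is a case of the division theorem of \cite{BellCatlin82, DF82}, and we include a short argument. Let $u$ and $h$ be holomorphic on $\Omega_{1}$, with $uh^{j}\in C^{\infty}(\overline{\Omega_{1}})$ for all $j\geq0$. For $L=\partial/\partial z_{i}$,
\[
j!\,u^{2}(Lh)^{j}=\sum_{l=0}^{j}\binom{j}{l}u(-h)^{j-l}L^{j}(uh^{l})\;,
\]
so the pair $u^{2}$, $Lh$ has the same property. By Lemma \ref{products} and induction, $J^{2^{|\beta|}}(\partial^{\beta}F_{i})^{j}$ is bounded for all $\beta$ and $j$. Hence, for every $\eps>0$,
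\begin{equation}\label{divide}
\log|\partial^{\beta}F_{i}|\leq C_{\beta,\eps}-\eps\log|J|\;.
\end{equation}

Let $z$ be near the boundary, and let $\delta=\delta_{1}(z)$. By Proposition \ref{distance}, Cauchy's estimate for the power sums, and \eqref{roots}, the image $F(B(z,\delta/8))$ contains a ball of radius $\delta^{C}$. So $|J(z_{*})|\geq\delta^{C}$ at some $z_{*}\in B(z,\delta/8)$, with a new constant $C$. The function $\log|J|$ is subharmonic and bounded above. Therefore its mean over $B(z_{*},\delta/2)$, and then its mean over the smaller ball $B(z,\delta/4)$, is at least $-C|\log\delta|$.

Averaging \eqref{divide} over $B(z,\delta/4)$, with $\eps$ small, gives $|\partial^{\beta}F(z)|\leq C_{\beta}\delta^{-1/2}$ for every $\beta$. Integration along normals now shows that all derivatives of $F$ are bounded. Theorem \ref{main2} is proved.

\end{document}
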